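\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\local}{$\mathsf{LOCAL}$\xspace}
\newcommand{\congest}{$\mathsf{CONGEST}$\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Near-Optimal Distributed Derandomization\\ for Short Certificates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The general method for derandomizing a local distributed algorithm builds a network decomposition and fixes the random bits cluster by cluster. Its overhead is now $\Ot(\log^2 n)$, which is about the limit of the method, while the best lower bound is $\Omega(\log n/\log\log n)$. We close this gap, up to $\poly(\log\log n)$ factors, for all algorithms whose failures have short certificates. No network decomposition is used.
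\begin{itemize}
\item[-] Suppose that the failures of a randomized algorithm are covered by conjunctions of $O(\log n)$ random bits, of total probability $n^{-\Omega(1)}$. We derandomize every such algorithm with overhead $\Ot(\log n)$. More generally, any nonnegative combination of local conjunctions of width $w$ can be rounded with loss $e^{\eps w}$ in $\Ot(w/\eps)$ rounds, whatever the degrees are. If every node only constrains its neighbors, the derandomization works with $O(\log n)$-bit messages.
\item[-] We solve the Lov\'asz Local Lemma under a polynomial criterion in $\Ot(\log n)$ deterministic rounds, for \emph{every} dependency degree, when the bad events are covered by conjunctions of width $O(\log(1/p))$. This includes $k$-SAT for all $k$, and it is optimal up to $\poly(\log\log n)$ factors.
\end{itemize}
The main ingredient is a coloring algorithm that uses its own unfinished output as its schedule.
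\end{abstract}

\tableofcontents

\section{Introduction and Related Work}

How many rounds does it cost to remove the randomness from a local distributed algorithm? Since the work of Rozho\v{n} and Ghaffari~\cite{RG20}, the overhead is known to be polylogarithmic, and all later progress on the general question has come from faster network decompositions. This paper takes a different route. For a broad class of algorithms, it reaches the optimal overhead up to $\poly(\log\log n)$ factors.

\subsection{Background}

\paragraph{Distributed Model} The network is a graph $G$ with at most $n$ nodes, which have distinct $O(\log n)$-bit identifiers and communicate in synchronous rounds. Messages are unbounded in the \local model~\cite{Lin92} and have $O(\log n)$ bits in the \congest model. Nodes know $n$ and the numerical parameters of the problem, and local computation is free. We write $N[u]$ for the closed neighborhood of $u$, and $B(u,r)$ for the ball of radius $r$ around it. Logarithms are binary, and $\Ot(T)$ stands for $T\cdot\poly(\log T,\log\log n)$.

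\paragraph{Certificates and Estimators} Each node holds some independent fair bits, at most $\poly(n)$ of them. A \emph{term} is the indicator that certain bits take prescribed values, and its \emph{width} is the number of these bits. An \emph{estimator of width $w$} is a linear combination, with nonnegative coefficients, of terms of width at most $w$. It \emph{covers} an event if it is at least $1$ whenever the event occurs. The terms are then the certificates of that event.

Any event that is decided by adaptively reading $w$ bits is covered by an estimator of width $w$ whose mean is the probability of the event: take one term for each accepting path of the decision tree. So is any event that contains its own union bound over conjunctions, with the mean now equal to that union bound. Many tail bounds also have this form~\cite{SSS95}. Only the individual terms have to be short. An estimator may involve any number of bits, and a bit may occur in any number of estimators.

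\subsection{State of the Art}

\paragraph{Derandomization} Ghaffari, Kuhn, and Maus~\cite{GKM17} and Ghaffari, Harris, and Kuhn~\cite{GHK18} reduced the derandomization of locally checkable problems to network decomposition. Rozho\v{n} and Ghaffari~\cite{RG20} gave the first polylogarithmic construction. The resulting overhead was lowered to $O(\log^5 n)$ by Ghaffari, Grunau, and Rozho\v{n}~\cite{GGR21}, to $\Ot(\log^3 n)$ by Ghaffari et al.~\cite{GGHIR23}, and to $\Ot(\log^2 n)$ by Ghaffari and Grunau~\cite{GG24}. The last paper also explains why this line must stop there. Using a decomposition costs its number of colors times its diameter, and in the worst case this product is $\widetilde\Omega(\log^2 n)$. The best known lower bound on the overhead is $\Omega(\log n/\log\log n)$, from sinkless orientation~\cite{BFH16,CKP19}.

Local rounding~\cite{GK21,FGGKR23} avoids decompositions, but it is designed for analyses that use pairwise independence. An analysis that holds with high probability typically needs terms of width $\log n$ or more. To our knowledge, no general bound below $\Ot(\log^2 n)$ was known at this width.

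\paragraph{Lov\'asz Local Lemma} Flin et al.~\cite{FGHMN26} recently solved the LLL under a polynomial criterion in $\poly(\log\log n)$ randomized rounds, for every dependency degree. With~\cite{GG24}, this gives $\Ot(\log^2 n)$ deterministic rounds. The deterministic lower bound is $\Omega(\log n)$~\cite{CKP19}.

\subsection{Our Contributions}

\paragraph{Direction 1 -- Derandomizing Union Bounds} Our main result replaces the second logarithm by a polynomial in $\log\log n$.

\begin{theorem}[Informal Version of Theorem~\ref{thm:main}]\label{thm:informal}
Let $c>1$ be a constant. Suppose that every node holds $O(\log n)$ bits and has a bad event that is covered by an estimator of width $O(\log n)$ and mean at most $n^{-c}$, over the bits in its closed neighborhood. Then an assignment avoiding all bad events can be found deterministically in $\Ot(\log n)$ rounds of the \congest model.
\end{theorem}

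\begin{corollary}\label{cor:derand}
Let $c>1$ be a constant. Consider an $r$-round randomized \local algorithm for a problem that can be checked in $r$ rounds. Suppose that the failure of the check at each node $u$ is covered by an estimator of width $O(\log n)$ and mean at most $n^{-c}$, over the bits in $B(u,2r)$. Then the problem can be solved deterministically in $r\cdot\Ot(\log n)$ rounds.
\end{corollary}

Both statements are optimal up to $\poly(\log\log n)$ factors (Remark~\ref{rem:lower}). As one application with small messages, we improve the $O(\log\Delta\cdot\log n)$-round coloring algorithm of Barenboim and Elkin~\cite{BE11} for graphs of large maximum degree $\Delta$.

\begin{corollary}\label{cor:coloring}
For every $0<\gamma\le 1/2$, an $O(\Delta^{1+2\gamma})$-coloring can be computed deterministically in $\Ot(\gamma^{-2}\log n)$ rounds of the \congest model.
\end{corollary}

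\paragraph{Direction 2 -- From Union Bounds to the Local Lemma} In the \local model, the failure probability only has to be small compared to the dependency degree.

\begin{theorem}[Informal Version of Theorem~\ref{thm:lll}]
Consider an LLL instance in which each event shares bits with fewer than $d$ others and is covered by an estimator of mean at most $p\le d^{-1000}$ and width $O(\min\{\log(1/p),\log n\})$. It can be solved deterministically in $\Ot(\log n)$ rounds of the \local model, for every $d$.
\end{theorem}

\begin{corollary}\label{cor:sat}
For every $k$, a $k$-CNF formula with $n$ clauses, each sharing variables with at most $2^{k/1000}-1$ others, can be satisfied deterministically in $\Ot(\log n)$ \local rounds on its dependency graph.
\end{corollary}

\paragraph{What We Do Not Prove} The assumption on the certificates is a real restriction. The event that a large neighborhood contains no node of a sparse random sample has no short certificates, and the known analyses of MIS and of network decomposition use such events. We do not improve the complexity of these two problems. For arbitrary algorithms, the best overhead remains $\Ot(\log^2 n)$. We have not tried to optimize the $\poly(\log\log n)$ factors.

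\subsection{Other Related Work}

\paragraph{Tools That We Borrow} Our basic step is the pairwise rounding of~\cite{GK21,FGGKR23}, which rests on weighted defective colorings~\cite{Kuh09,KS18}. We prove the version that we need in Section~\ref{sec:messages}. Pessimistic estimators are due to Raghavan~\cite{Rag88}, and the resilience of the majority function to a few corrupted votes goes back to Ben-Or and Linial~\cite{BL85}. Section~\ref{sec:lll} adapts the exponent amplification of Flin et al.~\cite{FGHMN26}. The contribution there is to track the width through the amplification and to make its repair step deterministic.

\paragraph{Higher-Order Derandomization} In the parallel setting, $(\log n)$-wise independence was derandomized by Berger and Rompel~\cite{BR91} and by Motwani, Naor, and Naor~\cite{MNN94}, using a global seed. Ghaffari, Grunau, and Rozho\v{n}~\cite{GGR23} obtained Chernoff-like bounds in parallel by running many pairwise steps under multiplicative weights, and we use this principle too. Harris~\cite{Har19} used non-proper colorings to derandomize low-degree polynomials in the \local model. Bamberger et al.~\cite{BGKMU19} studied splitting problems, which are special cases of Theorem~\ref{thm:informal}. What is new here is the self-scheduling coloring of Theorem~\ref{thm:spread}, which makes the running time nearly linear in the width.

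\section{Faster Derandomization}\label{sec:main}

This section proves the following theorem. The size of the messages is dealt with in Section~\ref{sec:messages}.

\begin{theorem}\label{thm:main}
Let $w\ge 1$ be an integer and let $0<\eps\le 1$. Suppose that every node $u$ knows an estimator $f_u$ of width $w$ over the bits held in $N[u]$, and let $\mu=\sum_u \E f_u$. A deterministic \local algorithm finds, in $\Ot(w/\eps)$ rounds, an assignment $x$ with
\[
\sum_u f_u(x)\le e^{\eps w}\mu .
\]
Moreover, if every node holds $O(\log n)$ bits and $e^{\eps w}\mu\le 1/4$, then an assignment with $\sum_u f_u(x)<1$ can be found in $\Ot(w/\eps)$ rounds of the \congest model.
\end{theorem}

We derive it from a coloring theorem for weighted hypergraphs. Let $Q=2^k\ge 2$ be the number of colors. Every \emph{vertex} of the hypergraph is held by a node and has a distinct name of $O(\log(nQ))$ bits. Every hyperedge $e$ has a weight $a_e\ge 0$ and a \emph{host}, which is a node $u$ that knows $e$ and $a_e$ and such that all vertices of $e$ are held in $N[u]$.

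We count time in \emph{exchanges}. In one exchange, every vertex announces $O(\log(Q\log n))$ bits to the hosts around it, and every host sends at most two real numbers to each vertex held in its closed neighborhood. An exchange takes two \local rounds.

\begin{theorem}[Spreading]\label{thm:spread}
Let $\theta=1/(4096k)$. In $\Ot(Q)$ exchanges, a deterministic algorithm gives every vertex a color in $[Q]$, and lets the host of every hyperedge $e$ find a set $A_e\subseteq e$ of vertices with pairwise distinct colors, such that
\[
\sum_e a_e\exp\big(\theta\,|e\setminus A_e|\big)\le \sum_e a_e\exp\left(\frac{2|e|^2}{\theta Q}\right).
\]
\end{theorem}

\subsection{Intuition}

\paragraph{What the Coloring Is For} The method of conditional expectations can fix many bits at once if no term contains two of them. A coloring in which every term is rainbow may need $n$ colors. We settle for a coloring in which most bits of each term have distinct colors, and let the term assume the worst about its other bits. Each of those bits multiplies the weight of the term by a fixed factor. So we must control an \emph{exponential moment} of the number of collisions. Pairwise rounding only controls the first moment.

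\paragraph{A Circular Problem} Exponential moments can be controlled by multiplicative weights, provided that each step has a small effect on each hyperedge. A step has a small effect if few vertices of the hyperedge act in it. We therefore need a schedule that spreads the vertices of every hyperedge over time. But such a schedule is exactly the coloring that we are trying to compute.

\paragraph{Self-Scheduling} We let each vertex start with all $Q$ colors as candidates and delete them one at a time. A vertex may act at time $i$ only if $i$ is one of its candidates. Suppose that the lists have size $c$ and are well spread. Then about $|e|c/Q$ vertices of $e$ act at the same time, and each of them changes a $1/c$ fraction of its list. The total effect is about $|e|/Q$, \emph{independently of $c$}. Early on, many vertices act together but each action is tiny. Later, the actions are large but the vertices act alone. So lists of size $c$ are a good enough schedule for computing lists of size $c/2$, and $k$ halvings finish the job.

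The lists will not be perfectly spread. A hyperedge writes off each vertex that collides too much. For the remaining vertices, only a $\theta$ fraction of the actions happen in crowded steps, and we can afford to lose all control over those.

\subsection{Our Spreading Algorithm}\label{sec:algorithm}

Each step makes one call to the following lemma, which is proved in Section~\ref{sec:messages}.

\begin{lemma}[Pairwise rounding]\label{lem:pair}
Suppose that some vertices $v$ must each pick a label $j_v$ from a nonempty set $J_v\subseteq[Q]$. The cost is $g+h$, where $g$ is a sum of real functions of at most one label, and $h$ is a sum of nonnegative functions of two labels. Each summand is known to a host that is adjacent or equal to the holders of its vertices, and this host knows their sets $J_v$. In $\poly(k,\log\log n)$ exchanges, we can find labels of cost at most $\E g+2\,\E h$, where the expectations refer to independent uniform labels.
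\end{lemma}

\paragraph{Construction outline} Every vertex $v$ keeps a list $C_v\subseteq[Q]$, which is initially all of $[Q]$. There are $k$ phases of $Q$ steps each. At the start of phase $s$, all lists have size $c=Q/2^{s-1}$. Vertex $v$ then fixes its \emph{schedule} $S_v$, which consists of the $c/2$ smallest colors of $C_v$ and does not change during the phase. In step $i$, the vertices with $i\in S_v$ are \emph{active}. Each of them deletes one color $j_v$ from its current list and announces it. After the last phase, every list holds one color, and this is the color of the vertex.

\paragraph{Parameters of each hyperedge} The host of $e$ keeps a set $A_e\subseteq e$ of \emph{tracked} vertices, which is initially all of $e$. The \emph{load} of $v\in A_e$ and the \emph{score} of $e$ are
\[
\ell_e(v)=\theta^{-2}\sum_{u\in A_e\setminus\{v\}}\frac{|C_u\cap C_v|}{|C_u|\,|C_v|},
\qquad
Y_e=|e\setminus A_e|+\sum_{v\in A_e}\ell_e(v).
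\]
Before each phase, and once more at the end, the host \emph{cleans up}: as long as some tracked vertex has load greater than $1$, it removes one such vertex from $A_e$. The set $A_e$ changes at no other time. Let $\bar\ell_e(v)\le 1$ be the load of $v$ right after the clean-up of the current phase.

For step $i$ of phase $s$, let $T_{e,i}=\{v\in A_e: i\in S_v\}$. We call the step \emph{crowded} for $e$ if $|T_{e,i}|>1+\theta c$. Put $\tau_s=\theta(2-s/k)$ for $0\le s\le k$. The \emph{mass} and the \emph{allowance} of the step are
\[
m_{e,i}=\frac1c\sum_{v\in T_{e,i}}\bar\ell_e(v),
\qquad
\alpha_{e,i}=\begin{cases}16\,\tau_s\,m_{e,i}&\text{if the step is crowded for $e$,}\\ 1000\,\tau_s^2\,m_{e,i}&\text{otherwise.}\end{cases}
\]
The host can compute all of these at the start of the phase.

\paragraph{Description of a step} Fix step $i$ of phase $s$, and write $\tau=\tau_s$. Let $C_v$ be the list of $v$ before the step, let $c_v$ be its size, and let $c'_v$ be its size after the step. Fix a hyperedge $e$ and write $T=T_{e,i}$. For distinct $u,v\in A_e$, the step changes the size of $C_u\cap C_v$ to
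\[
|C_u\cap C_v|-\one[u\in T,\ j_u\in C_v]-\one[v\in T,\ j_v\in C_u]+\one[u,v\in T,\ j_u=j_v].
\]
Hence the score of $e$ changes by $\delta=D-P+W$, where
\begin{gather*}
D=\theta^{-2}\sum_{u\ne v\in A_e}|C_u\cap C_v|\left(\frac1{c'_uc'_v}-\frac1{c_uc_v}\right),
\qquad
W=\theta^{-2}\sum_{u\ne v\in T}\frac{\one[j_u=j_v]}{c'_uc'_v},\\
P=\sum_{v\in T}P_v,\qquad P_v=2\theta^{-2}\sum_{u\in A_e\setminus\{v\}}\frac{\one[j_v\in C_u]}{c'_uc'_v}.
\end{gather*}
Sums over $u\ne v$ run over ordered pairs. The number $D$ does not depend on the choices, and $P_v$ depends only on $j_v$. Define
\[
F_e=1+\tau\delta+\tau^2(D^2+P^2),\qquad h_e=\tau W+\tau^2\sum_{u\ne v\in T}P_uP_v .
\]
Then $h_e$ is a sum of nonnegative functions of two labels, and $F_e-h_e$ is a sum of functions of at most one label. With $Y_e$ denoting the score before the step, put
\[
b_e=a_e\exp\Big(\tau Y_e+\sum_{i'>i}\alpha_{e,i'}\Big).
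\]
The active vertices choose their colors $j_v\in C_v$ by Lemma~\ref{lem:pair}. The cost is $\sum_e b_eF_e$, summed over the hyperedges for which the step is not crowded.

\paragraph{Construction invariants} Define a potential $\Phi$ as follows. After step $i$ of phase $s$, including $i=0$, it is $\sum_e a_e\exp(\tau_sY_e+\sum_{i'>i}\alpha_{e,i'})$. Before the first phase, it is $\sum_e a_e\exp(\tau_0Y_e)$. The analysis rests on two invariants.
\begin{enumerate}
\item Invariant 1: Throughout a phase, all lists have size at least $c/2$, and every $v\in A_e$ satisfies $\sum_{u\in A_e\setminus\{v\}}|C_u\cap C_v|\le\theta^2c^2\,\bar\ell_e(v)$.
\item Invariant 2: The potential $\Phi$ never increases.
\end{enumerate}

\subsection{Proving the Two Invariants}

Invariant 1 is immediate. Every vertex acts exactly $c/2$ times in a phase. The inequality is an equality at the start of the phase, and lists only shrink. We now turn to Invariant 2.

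\begin{proposition}\label{prop:bounds}
Fix a step and a hyperedge, and let $m=m_{e,i}$. For all choices of the active vertices,
\[
-P\le\delta\le D\le 16m\qquad\text{and}\qquad P_v\le 8 .
\]
For independent uniform choices, $\E\delta=0$, $\E P\le 16m$, and $\E W\le 16m/c$.
\end{proposition}
\begin{proof}
If $j_u=j_v$, then $j_v\in C_u$. So $0\le W\le P/2$. As $D\ge 0$, this gives $-P\le\delta\le D$.

All list sizes are at least $c/2$, and therefore
\[
\frac1{c'_uc'_v}-\frac1{c_uc_v}\le\frac1{c'_uc'_v}\left(\frac{\one[u\in T]}{c_u}+\frac{\one[v\in T]}{c_v}\right)\le\frac{8}{c^3}\big(\one[u\in T]+\one[v\in T]\big).
\]
By Invariant 1, we get $D\le 16\theta^{-2}c^{-3}\sum_{v\in T}\theta^2c^2\bar\ell_e(v)=16m$.

Next, $P_v$ is at most $8\theta^{-2}c^{-2}$ times the number of tracked $u\ne v$ with $j_v\in C_u$. Summing over all $j_v\in C_v$ and using Invariant 1 shows that the $c_v$ possible values of $P_v$ add up to at most $8\bar\ell_e(v)$. Hence $P_v\le 8$ and $\E P_v\le 16\bar\ell_e(v)/c$, which gives $\E P\le 16m$.

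For distinct $u,v\in T$, we have $\Pr[j_u=j_v]=|C_u\cap C_v|/(c_uc_v)\le 4|C_u\cap C_v|/c^2$. Thus
\[
\E W\le 16\theta^{-2}c^{-4}\sum_{v\in T}\theta^2c^2\bar\ell_e(v)=16m/c.
\]

Finally, $|C_u\cap C_v|/(|C_u||C_v|)$ is the probability that independent uniform elements of the two lists coincide. Deleting a uniform element and then drawing a uniform remaining element gives a uniform element of the original list. So the expectation of this ratio does not change, and $\E\delta=0$.
\end{proof}

\begin{proposition}\label{prop:step}
No step increases $\Phi$.
\end{proposition}
\begin{proof}
A hyperedge $e$ contributes $b_e\exp(\alpha_{e,i})$ to $\Phi$ before the step, and $b_e\exp(\tau\delta)$ after it. If the step is crowded for $e$, then $\tau\delta\le 16\tau m=\alpha_{e,i}$ by Proposition~\ref{prop:bounds}, whatever the vertices choose.

Suppose that the step is not crowded for $e$. Then $m\le|T|/c\le 1/c+\theta\le 1$. Since $\theta\le\tau\le 2\theta$, we have $\tau\delta\le 16\tau\le 1$. The inequality $e^z\le 1+z+z^2$ holds for all $z\le 1$, and $\delta^2\le D^2+P^2$. Hence $\exp(\tau\delta)\le F_e$ for all choices.

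Under independent uniform choices, Proposition~\ref{prop:bounds} gives
\[
D^2\le 256m,\qquad \sum_{v\in T}\E P_v^2\le 8\,\E P\le 128m,\qquad \sum_{u\ne v\in T}\E[P_uP_v]\le(\E P)^2\le 256m .
\]
So $\E F_e\le 1+640\tau^2m$. If $|T|\le 1$, then $h_e=0$. If $|T|\ge 2$, then $\theta c\ge 1$ because the step is not crowded, and so $\E W\le 16\theta m\le 16\tau m$. In both cases, $\E h_e\le 272\tau^2m$.

Summing over the hyperedges for which the step is not crowded, Lemma~\ref{lem:pair} yields
\[
\sum_e b_e\exp(\tau\delta)\le\sum_e b_e(\E F_e+\E h_e)\le\sum_e b_e(1+912\tau^2m_{e,i})\le\sum_e b_e\exp(\alpha_{e,i}).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:phase}
A clean-up does not increase any score, and the start of a phase does not increase $\Phi$.
\end{proposition}
\begin{proof}
Removing $v$ from $A_e$ changes $Y_e$ by $1-2\ell_e(v)$, which is negative when $\ell_e(v)>1$.

Now consider phase $s$ right after its clean-up, and let $\Lambda=\sum_{v\in A_e}\bar\ell_e(v)\le Y_e$. Every vertex is active $c/2$ times, so the masses of all steps add up to $\Lambda/2$. If $v\in A_e$ is active in a crowded step $i$, then more than $\theta c$ other tracked vertices have the color $i$ in their lists at the start of the phase, and so does $v$. By Invariant 1, this happens for at most $\theta^2c^2/(\theta c)=\theta c$ steps. Hence the masses of the crowded steps add up to at most $\theta\Lambda$. It follows that
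\[
\sum_i\alpha_{e,i}\le 16\tau_s\theta\Lambda+500\tau_s^2\Lambda\le 516\tau_s^2Y_e\le 2064\,\theta^2Y_e\le\frac{\theta}{k}Y_e=(\tau_{s-1}-\tau_s)Y_e .
\]
So $\tau_sY_e+\sum_i\alpha_{e,i}\le\tau_{s-1}Y_e$. Just before the phase, the potential was $\sum_ea_e\exp(\tau_{s-1}Y_e)$, with scores at least as large as the present ones.
\end{proof}

\subsection{Wrapping up}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Initially, $Y_e\le|e|^2/(\theta^2Q)$ and $\tau_0=2\theta$. At the end, $\tau_k=\theta$ and $Y_e\ge|e\setminus A_e|$. The claimed inequality thus follows from Propositions~\ref{prop:step} and~\ref{prop:phase}. After the final clean-up, all lists are singletons and all loads are at most $1$. Two tracked vertices of the same color would have load at least $\theta^{-2}>1$, so the colors in $A_e$ are distinct. There are $kQ$ steps, each of which takes $\poly(k,\log\log n)$ exchanges.
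\end{proof}

Theorem~\ref{thm:spread} can pay a factor of only $e^{\theta}$ for an untracked vertex, whereas assuming the worst about a bit costs a factor of $2$. We bridge this gap by replacing each bit with a majority vote.

\begin{proof}[Proof of Theorem~\ref{thm:main} in the \local model]
Let $Q=2^k\ge 2$ be the smallest power of two with $Q\ge 50w/(\eps\theta^5)$, where $\theta=1/(4096k)$. Then $Q=\Ot(w/\eps)$. Let $R$ be the smallest odd integer with $R\ge 4/\theta^2$, so that $R\le 5/\theta^2$. Replace each bit by $R$ \emph{copies}, held by the same node. The copies are the vertices of our hypergraph. We will assign a value to every copy, and then set each bit to the majority of its copies.

Consider a term of $f_u$ with coefficient $\beta$, which requires the bits $b\in B$ to take the values $y_b$. It gives a hyperedge $e$ that is hosted by $u$, consists of all copies of the bits in $B$, and has weight $a_e=\beta 2^{-|B|}$. Thus $|e|\le wR$ and $\sum_ea_e=\mu$. Apply Theorem~\ref{thm:spread}.

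Define a function $Z_e$ of the values of the copies in $A_e$ as follows. For each $b\in B$, overwrite the copies of $b$ outside $A_e$ with $y_b$. Let $Z_e=\beta$ if the majority for every $b\in B$ is then $y_b$, and let $Z_e=0$ otherwise. Majority is monotone, so $Z_e$ is always at least the contribution of this term to $f_u$.

Overwriting $t$ of $R$ fair bits with $y_b$ raises the number of votes for $y_b$ by at most $t$. Every value of a $\mathrm{Binomial}(R,1/2)$ variable has probability at most $1/\sqrt R$. So the majority equals $y_b$ with probability at most $\frac12+t/\sqrt R\le\frac12e^{\theta t}$. For independent uniform values of the copies, we therefore have $\E Z_e\le a_e\exp(\theta|e\setminus A_e|)$, and
\[
\sum_e\E Z_e\le\mu\exp\left(\frac{2w^2R^2}{\theta Q}\right)\le\mu\exp\left(\frac{50w^2}{\theta^5Q}\right)\le e^{\eps w}\mu .
\]

Now go through the $Q$ colors. Each copy of the current color takes the value that minimizes the conditional expectation of $\sum_eZ_e$. Each $Z_e$ depends on at most one copy of this color, so the effects of the simultaneous choices add up, and the conditional expectation does not increase. This takes $O(Q)$ exchanges. At the end, $\sum_uf_u(x)\le\sum_eZ_e\le e^{\eps w}\mu$.
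\end{proof}

Theorem~\ref{thm:informal} follows, for large $n$, by taking $\eps$ to be a constant so small that $e^{\eps w}\le n^{(c-1)/2}$. For Corollary~\ref{cor:derand}, every node gathers its neighborhood of radius $O(r)$ and finds a suitable estimator by exhaustive search. We run the \local algorithm of Theorem~\ref{thm:main} on $G^{2r}$ with such an $\eps$, and then execute the randomized algorithm with the bits that we found.

\begin{remark}\label{rem:lower}
Orienting the edges of a $\Delta$-regular graph so that no node is a sink takes $\Omega(\log_\Delta n)$ deterministic rounds~\cite{BFH16,CKP19}. Give each edge one bit, held by one of its endpoints. Being a sink is then a single term of width $\Delta$ and probability $2^{-\Delta}$. With $\Delta=4\lceil\log n\rceil$, this shows that Theorem~\ref{thm:informal} and Corollary~\ref{cor:derand} cannot be improved below $\Omega(\log n/\log\log n)$. With $\Delta$ a large constant, it gives an $\Omega(\log n)$ lower bound in the setting of Theorem~\ref{thm:lll}.
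\end{remark}

\subsection{Example Applications: Partitioning and Coloring}

The next corollary shows how the theorem handles estimators that involve arbitrarily many bits. It uses the symmetric polynomials of Schmidt, Siegel, and Srinivasan~\cite{SSS95}.

\begin{corollary}\label{cor:partition}
Let $0<\gamma\le 1/2$, and let $K$ be a power of two with $2\le K\le 2n^2$. In $\Ot(\gamma^{-2}\log n)$ rounds of the \congest model, we can deterministically partition the nodes into $K$ parts so that every node has $O(\Delta/K^{1-\gamma}+\gamma^{-1}\log n)$ neighbors in each part.
\end{corollary}
\begin{proof}
Each node holds $\log K$ bits, which name its part. Put
\[
t=\left\lceil\frac{10\log n}{\gamma\log K}\right\rceil,\qquad w=t\log K=O(\gamma^{-1}\log n),\qquad m=\max\big\{t,\lceil e\Delta/K^{1-\gamma}\rceil\big\}.
\]
Let $f_u$ be the number of $t$-sets of neighbors of $u$ that lie in a single part, divided by $\binom mt$. This is an estimator of width $w$, and it is at least $1$ if $u$ has $m$ neighbors in one part. Moreover,
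\[
\E f_u\le K\cdot K^{-t}\binom\Delta t\Big/\binom mt\le K\left(\frac{e\Delta}{Km}\right)^t\le K\,2^{-\gamma w}.
\]
With $\eps=\gamma/4$, we have $e^{\eps w}\le 2^{\gamma w/2}$. Hence $e^{\eps w}\mu\le 2n^3\,2^{-\gamma w/2}\le 2/n^2$, which is at most $1/4$ for $n\ge 3$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coloring}]
A graph of maximum degree $M$ can be colored with $M+1$ colors in $O(M+\log^*n)$ \congest rounds~\cite{BEK14}. Let $M=\lceil\gamma^{-1}\log n\rceil$. If $\Delta\le M$, we are done. Otherwise, apply Corollary~\ref{cor:partition} with the smallest power of two $K$ such that $K^{1-\gamma}\ge\Delta/M$. Every part induces a graph of maximum degree $O(M)$. We color all parts in parallel, with disjoint palettes. The number of colors is $O(KM)=O(\Delta^{1/(1-\gamma)})=O(\Delta^{1+2\gamma})$.
\end{proof}

\section{The Lov\'asz Local Lemma for Every Degree}\label{sec:lll}

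An \emph{instance with parameters $(d,w,p)$} is a graph $G$ with $|N[v]|\le d$ for all $v$, where $d\ge 2$. Every node $v$ knows a set $V(v)$ of fair bits and an estimator $f_v$ over $V(v)$, of width $w$ and mean at most $p$. Distinct nodes whose sets intersect are adjacent. Each bit is held by a node whose set contains it. A \emph{solution} is an assignment $x$ with $f_v(x)<1$ for all $v$. Observe that $|B(v,r)|\le d^r$.

\begin{theorem}\label{thm:lll}
Suppose that $p\le d^{-1000}$, and let $\kappa=\max\{1,\,w/\min\{\log(1/p),\log n\}\}$. Then a solution can be found deterministically in $\Ot(\kappa^2\log n)$ rounds of the \local model.
\end{theorem}

\subsection{Amplifying the Exponent}

The following lemma adapts the amplification of Flin et al.~\cite{FGHMN26}. Their dangerous events are replaced by estimators, so that the width grows at nearly the same rate as $\log(1/p)$. We use two published results.
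\begin{itemize}
\item In any graph, an independent set within distance $O(\log\log n)$ of every node can be computed deterministically in $\Ot(\log n)$ \local rounds~\cite{GG24}.
\item A graph of maximum degree at most $h$ can be colored with $O(h^2)$ colors in $O(\log^*n)$ rounds~\cite{Lin92}.
\end{itemize}

\begin{lemma}\label{lem:amplify}
Consider an instance on $G$ with parameters $(d,w,p)$, and let $h\ge 1$ be an integer with $p\le d^{-22h}$. In $O(1)$ rounds, we can construct an instance on $G^{11}$, over the same bits, with parameters
\[
\big(d^{11},\ (h+1)w,\ p^{(h+1)/2}\big).
\]
Any solution of the new instance can be turned into a solution of the old one in $\Ot(\log n)+O(h^2\log\log n)$ deterministic rounds.
\end{lemma}
\begin{proof}
\emph{The new instance.} For a set $T$ of nodes, let $X(T)$ be the union of the sets $V(u)$ over all $u$ within distance $1$ of $T$. Let $f_v^T(x)$ be the expectation of $f_v$ when the bits in $X(T)$ are drawn afresh and all other bits keep their values in $x$. This is an estimator over $V(v)$ with width $w$ and the same mean as $f_v$. Define
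\[
g_v=d^{3h}\sum_{T\subseteq B(v,2),\ |T|\le h}f_v^T,
\qquad
f'_v=\sum_{I}\ \prod_{u\in I}g_u ,
\]
where $I$ runs over the independent sets of $G$ of size $h+1$ inside $B(v,5)$. Put $V'(v)=\bigcup_{u\in B(v,5)}V(u)$. Two such sets can intersect only if their nodes are within distance $11$.

There are at most $(d^2+1)^h\le d^{3h}$ sets $T$, so $\E g_v\le d^{6h}p$. The factors in each product use disjoint bits. Hence $f'_v$ is an estimator of width $(h+1)w$, and
\[
\E f'_v\le\big(d^5\cdot d^{6h}p\big)^{h+1}\le\big(d^{11h}p\big)^{h+1}\le p^{(h+1)/2}.
\]

\emph{Choosing centers.} Let $x$ solve the new instance. Call $v$ \emph{dangerous} if $g_v(x)\ge 1$, and let $H$ be the subgraph of $G$ induced by the dangerous nodes. Since $f'_v(x)<1$, every independent set $S$ of $H$ satisfies
\begin{equation}\label{eq:sparse}
|S\cap B(v,5)|\le h\qquad\text{for all }v .
\end{equation}
Balls are always taken in $G$. In particular, $G^5[S]$ has maximum degree less than $h$, and we can color it with $O(h^2)$ colors.

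We compute a maximal independent set of $H$ by filling in a ruling set, in the spirit of~\cite{GV07}. Start with an independent set $S$ of $H$ that is within distance $\beta=O(\log\log n)$, in $H$, of every dangerous node. Repeat the following $\beta$ times. Color $G^5[S]$ and go through its colors. Each node $s$ of the current color greedily adds dangerous nodes of $B(s,2)$ to the independent set, until none can be added. Two nodes of the same color are at distance at least $6$, so their additions are not adjacent.

After one repetition, every dangerous node within distance $2$ of the old set is in the new set or adjacent to it. So every distance in $H$ to the set that was at least $2$ drops by at least $1$. In the end, $S$ is a maximal independent set of $H$. We call its nodes \emph{centers}.

\emph{Repairing.} Erase the values of the bits in $X(S)$. We claim that the conditional expectation of every $f_v$ is now less than $d^{-3h}$. If $v$ is dangerous, then all bits of $V(v)$ are erased, and the expectation is at most $p$. Otherwise, let $T=S\cap B(v,2)$. Then $|T|\le h$ by~\eqref{eq:sparse}, and $X(S)$ and $X(T)$ contain the same bits of $V(v)$. So the conditional expectation is $f_v^T(x)\le d^{-3h}g_v(x)<d^{-3h}$.

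Assign each erased bit to one center $s$ such that the bit lies in $X(\{s\})$. Color $G^5[S]$ once more and go through the colors. Each center $s$ of the current color fixes all bits assigned to it. This affects only the estimators of the at most $d^2$ nodes in $B(s,2)$, and no other center of the same color affects them. An estimator with conditional expectation zero stays at zero. For each other one, the ratio of its new to its old conditional expectation has mean $1$ under a random choice. Thus $s$ has a choice for which these ratios add up to at most $d^2$, and it takes this choice.

By~\eqref{eq:sparse}, each estimator is affected by at most $h$ centers. Its final value is therefore less than $d^{-3h}\cdot d^{2h}\le 1$. The running time is $\Ot(\log n)$ for the ruling set, plus $O(\beta(h^2+\log^*n))$ for the rest.
\end{proof}

\subsection{Reaching the Union Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
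Let $s^*=4\log n$, and set $s=\min\{\log(1/p),s^*\}$. All estimators have mean at most $2^{-s}$, and $w/s\le\kappa$. As long as $s<s^*$, let $\lambda=s/\log d$ and apply Lemma~\ref{lem:amplify} with
\[
h=\min\big\{\lfloor\lambda/22\rfloor,\ \lceil 2s^*/s\rceil\big\}.
\]
Here $d$, $w$ and $s$ always refer to the current instance. The application replaces $s$ by $(h+1)s/2\le s^*+s\le 2s^*$, and it doubles the ratio $w/s$.

If $h=\lceil 2s^*/s\rceil$, the new value of $s$ is at least $s^*$, and we stop. Otherwise, the new value of $\lambda$ is $(h+1)\lambda/22\ge\lambda^2/484$. In the first application we have $\lambda\ge 1000$. So $h\ge 1$ always holds, and $\lambda/484\ge 2^{2^i}$ after $i$ applications of the second kind. Since $\lambda\le s<s^*$ while we continue, there are $t\le\log\log\log n+O(1)$ applications in total. In each of them, $h^2\le(s/22)(3s^*/s)\le s^*$.

The final instance lives on $G^{11^t}$, and $11^t=\poly(\log\log n)$. Its means add up to at most $n^{-3}$, and its width is at most $w^*=\lceil 2^{t+1}\kappa s^*\rceil=\kappa\cdot\Ot(\log n)$. Apply Theorem~\ref{thm:main} with width $w^*$ and $\eps=(\log n)/w^*$. Since $e^{\log n}\le n^{3/2}$, this gives a solution, in $\Ot(w^*/\eps)=\Ot(\kappa^2\log n)$ rounds. We then undo the $t$ applications of Lemma~\ref{lem:amplify} in reverse order, each in $\Ot(\log n)$ rounds of $G$.
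\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
The violation of a clause is one term of width $k$ and mean $2^{-k}$. If $k\le 4\log n$, apply Theorem~\ref{thm:lll} with $d=2^{k/1000}$ and $\kappa\le 4$. (If $d<2$, the clauses are disjoint and there is nothing to do.) If $k>4\log n$, shorten every clause to $\lceil 4\log n\rceil$ literals and apply Theorem~\ref{thm:main} with $\eps=1/4$.
\end{proof}

\section{Pairwise Rounding with Small Messages}\label{sec:messages}

It remains to prove Lemma~\ref{lem:pair} and the \congest part of Theorem~\ref{thm:main}. The first proof follows~\cite{GK21,FGGKR23}. We spell it out because we need to know which numbers are sent.

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
We halve the sets $J_v$ in $k$ stages. Let $g_t$ and $h_t$ be the expectations of $g$ and $h$ when the labels are uniform on the sets that remain after $t$ stages. We ensure that $g_t+(2-t/k)h_t$ does not increase with $t$, which proves the lemma.

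\emph{A defective coloring.} Consider stage $t+1$. Give each pair of vertices a weight equal to its expected contribution to $h$, so that the total weight is $h_t$. Let $\eta=1/(18k)$. We first find a coloring in which the monochromatic pairs have weight at most $\eta h_t$.

Suppose that we have a coloring with $M$ colors. Let $r=\lceil\log M\rceil$, and let $q$ be the smallest power of two with $q\ge 4r/\eta$. Identify the colors with distinct polynomials of degree less than $r$ over $\mathbb F_q$, and let $\pi_v$ be the polynomial of $v$. For $z\in\mathbb F_q$, let the \emph{penalty} of $z$ at $v$ be the weight of the pairs $\{u,v\}$ with $\pi_u\ne\pi_v$ and $\pi_u(z)=\pi_v(z)$. Its average over $z$ is at most $r/q$ times the total weight at $v$. Vertex $v$ finds a point $z_v$ whose penalty is at most the average. It does so by fixing the $\log q$ bits of $z_v$ one by one, each time learning the two conditional averages from the hosts. Its new color is $(z_v,\pi_v(z_v))$.

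A pair that becomes monochromatic is counted in the penalties of its ends. So the monochromatic weight grows by at most $2(r/q)h_t\le\eta h_t/2$. We perform this reduction twice, starting from the names of the vertices. The result has monochromatic weight at most $\eta h_t$ and uses $\poly(k,\log\log n)$ colors.

\emph{Halving.} Split each set $J_v$ with at least two elements into two halves, in a canonical way. Each half has at least a third of the elements. Let $\lambda=2-(t+1)/k$, and let $h'$ be the part of $h$ that comes from pairs that are not monochromatic. Go through the colors. Each vertex of the current color keeps the half that gives the smaller expectation of $g+\lambda h'$. No summand of this function involves two vertices of the same color, so its expectation does not increase.

The expected contribution of a monochromatic pair grows by a factor of at most $9$. Therefore
\[
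g_{t+1}+\lambda h_{t+1}\le g_t+\lambda h_t+9\lambda\eta h_t\le g_t+(\lambda+1/k)h_t,
\]
as required. Each stage takes $\poly(k,\log\log n)$ exchanges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in the \congest model]
The hosts know the names of the vertices. They follow all lists, label sets and auxiliary colors from the announcements, so they can compute everything that they have to send. The only obstacle is that they send real numbers.

Every decision in the algorithm has the same form. A vertex has two options, receives one number per option from each host around it, and takes the option with the smaller sum. In Lemma~\ref{lem:pair}, a host only needs to report the summands that involve this vertex.

Let the potential be $\Phi$ during the spreading algorithm, and the conditional expectation of $\sum_eZ_e$ afterwards. With exact numbers, it starts at $e^{\eps w}\mu\le 1/4$ or less and never increases. Hyperedges have at most $wR\le Q$ vertices, $\sum_eb_e\le\Phi$, and $W\le P\le 8Q$ by Proposition~\ref{prop:bounds}. So as long as the potential is at most $1$, the absolute values of all numbers sent in one exchange add up to $Q^{O(1)}$.

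Fix a large constant $C$. The hosts replace numbers of absolute value below $(nQ)^{-C}$ by zero, and send all others in floating point with relative error at most $(Q\log n)^{-C}$. Each number then takes $O(\log(Q\log n))$ bits. Only $\poly(nQ)$ numbers are sent in an exchange, so their total error is at most $(Q\log n)^{-C+O(1)}$.

If a vertex takes the worse option, the difference between the two true sums is at most the total error in the numbers that it received. This difference is added to our bound on the potential, multiplied by at most $9\lambda\le 18$ when it concerns a penalty. There are only $(Q\log n)^{O(1)}$ exchanges. For large $C$, all these additions together are less than $1/2$. Hence the potential stays below $1$, and $\sum_uf_u(x)<1$ at the end.

Finally, each node holds $O(R\log n)$ vertices. One exchange thus sends $O(R\log n\cdot\log(Q\log n))$ bits over each edge, which takes $\poly(k,\log\log n)$ rounds. The $\Ot(Q)$ exchanges take $\Ot(w/\eps)$ rounds in total.
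\end{proof}

\end{document}
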